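\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\rk}{rk}

\title[Nets of quadrics and Artin's conjecture]{On singularities of nets of quadrics and Artin's conjecture for three quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Artin's conjecture predicts that three quadratic forms in $13$ variables over a $p$-adic field have a nontrivial common zero. We prove this whenever the residue field has more than two elements, and in particular for every odd $p$. Over $\Q_p$ it was previously known for $p\geq 11$. The proof analyzes the secant lines of an intersection of three quadrics over a finite field all of whose rational points are singular. The case of residue field $\F_2$ remains open.
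\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$ with ring of integers $\OO$, uniformizer $\pi$, and residue field $k=\F_q$. Quadratic forms $Q_1,\dots,Q_r\in\OO[x_1,\dots,x_n]$ determine two intersections of quadrics: one over $K$, and its reduction over $k$. Artin's conjecture for quadratic forms \cite{Artin} asserts that the first has a $K$-point as soon as $n>4r$. The bound cannot be lowered, as one sees from $r$ copies of the norm form of the quaternion division algebra in disjoint sets of variables.

The conjecture is known for $r\leq 2$. This article concerns the first open case, $r=3$. The usual approach is to choose a good integral model and to find a smooth $k$-point on its reduction by counting, which requires $q$ to be large. We instead describe the reductions that have no smooth $k$-point, and show that one of their singular points must lift.

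\subsection{Statement of results}

\begin{theorem}\label{thm:main}
Let $K$ be a finite extension of $\Q_p$ whose residue field has at least $3$ elements. Then any three quadratic forms over $K$ in at least $13$ variables have a nontrivial common zero over $K$.
\end{theorem}

Theorem~\ref{thm:main} rests on a statement about finite fields. A \emph{pencil} (respectively, a \emph{net}) is a space of quadratic forms of dimension $2$ (respectively, $3$) on a $k$-vector space $V$. For a space $\Lambda$ of forms, let $w(\Lambda)$ be the least codimension of a subspace of $V$ on which all of $\Lambda$ vanishes. We call a pencil or net $W$ \emph{stable} if
\[
w(\Lambda)>2\dim\Lambda \quad\text{for every nonzero subspace }\Lambda\subseteq W.
\]
Let $Z\subseteq\PP(V)$ be the set of $k$-rational common zeros of $W$. For $x\in Z$, let $T_x\subseteq V$ be the common kernel of the differentials at $x$ of the members of $W$. The zero $x$ is \emph{smooth} if $T_x$ has codimension $\dim W$.

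\begin{theorem}\label{thm:nets}
Let $q\geq 3$ and let $W$ be a stable net on a $k$-vector space $V$ of dimension $m$. Assume that no nonzero vector lies in the radical of every member of $W$, and that $W$ has no smooth zero. Then:
\begin{enumerate}[(a)]
\item Each $x\in Z$ lies in the radical of a nonzero member $g_x\in W$ which is unique up to scaling.
\item The restriction of $g_x$ to $T_x$ has rank at least $2$.
\item We have $m\in\{8,9\}$, and the forms $g_x$ span a subspace of $W$ of dimension at least $m-6$.
\end{enumerate}
\end{theorem}

We do not prove Artin's conjecture when $q=2$. Theorem~\ref{thm:nets} is false in that case; see Example~\ref{ex:two}.

\subsection{An application to rational points}

In a recent preprint, Kim and Yeon \cite[Theorem~1.2]{KY} show that a smooth complete intersection of $r$ quadrics in $\PP^{n-1}_\Q$, with $n\geq 4r+1$, has a rational point provided that it has points over $\mathbb{R}$ and over $\Q_p$ for all $p\leq(2r)^r$. They note that for $r=3$ the primes $2,3,5,7$ still need to be checked. Theorem~\ref{thm:main} removes three of these.

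\begin{corollary}
A smooth complete intersection of three quadrics in $\PP^{n-1}_\Q$, with $n\geq 13$, has a rational point if and only if it has points over $\mathbb{R}$ and over $\Q_2$.
\end{corollary}

\subsection{Historical notes}

The case $r=1$ is due to Hasse, and the case $r=2$ to Demyanov \cite{Dem}; see also \cite{BLM}. Birch and Lewis \cite{BL} treated $r=3$ for large odd $q$, and in 1980 Schuur \cite{Schuur} reached all odd $q\geq 11$. For any $r$, Ax and Kochen \cite{AK} proved the conjecture over $\Q_p$ for all but finitely many $p$, and Heath-Brown \cite{HBsystems} proved it whenever $q\geq(2r)^r$. With no condition on $p$, three quadratic forms over $\Q_p$ are known to have a common zero in $17$ variables. Artin's conjecture fails for quartic forms \cite{Ter}, and Heath-Brown asks in his survey \cite{HBicm} whether it holds for systems of quadratic forms at every prime.

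Our minimal models are those of \cite{BL,HBsystems}, and stability is the condition on the reduction used there. We also keep track of the forms modulo $\pi^2$, as is customary for diagonal forms \cite{DL}. Two elementary facts from the classical theory of nets appear throughout: a singular point of the base locus is a vertex of some member, and a secant line of the base locus lies on a pencil of members. Kulkarni and Vemulapalli \cite[Sections~4 and~5.1]{KV} develop both for arbitrary linear systems of quadrics.

\subsection{Outline}

Section~\ref{sec:setup} fixes notation and collects point counts, and Section~\ref{sec:pencils} treats pencils. In Section~\ref{sec:sing} we prove parts (a) and (b) of Theorem~\ref{thm:nets}. In Section~\ref{sec:secants} we study secant lines and prove part (c). We deduce Theorem~\ref{thm:main} in Section~\ref{sec:lift}.

\section{Notation and point counts}\label{sec:setup}

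We assume that $q\geq 3$, except in Example~\ref{ex:two}. The characteristic of $k$ is arbitrary. We use the same letter for a point of $\PP(V)$ and for a vector representing it.

\subsection{Quadratic forms}

The polar form of a quadratic form $f$ is $f(x,y):=f(x+y)-f(x)-f(y)$, so the differential of $f$ at $x$ is $f(x,\cdot)$. The \emph{radical} of $f$ is the subspace
\[
\rad f:=\{x\in V: f(x)=0,\ f(x,\cdot)=0\},
\]
and the rank $\rk f$ is its codimension. A \emph{smooth zero} of $f$ is a zero outside $\rad f$. We set $\epsilon(f)=0$ if the rank is odd. A form of even rank is either hyperbolic, with $\epsilon(f)=1$, or elliptic, with $\epsilon(f)=-1$. Thus $w(f)\geq 3$ if and only if $\rk f\geq 5$ or $f$ is elliptic of rank $4$. A linear form is \emph{tangent} to $f$ if it equals $f(u,\cdot)$ for a smooth zero $u$.

The following facts are standard consequences of the classification of quadratic forms over $k$.
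\begin{enumerate}
\item[(F1)] A form of rank $\rho$ in $m$ variables has $q^{m-1}+\epsilon(f)(q-1)q^{m-1-\rho/2}$ zeros.
\item[(F2)] A form has no smooth zero if and only if it has rank at most $1$ or is elliptic of rank $2$. Otherwise its smooth zeros span $V$.
\item[(F3)] Let $\ell\neq 0$ be a linear form. If $\ell$ is nonzero on $\rad f$, then $f|_{\ker\ell}$ has the same rank and the same $\epsilon$ as $f$. If $\ell$ is tangent to $f$, the rank drops by $2$ and $\epsilon$ is unchanged. In all other cases the rank drops by $1$. In particular, a tangent plane to an elliptic quadric in $\PP^3$ contains exactly one rational point of the quadric.
\item[(F4)] A polynomial of degree $2$ with quadratic part $f$ has a zero if $\rk f\geq 2$. It has a zero with nonzero differential if $f$ has a smooth zero.
\end{enumerate}
For (F4), restrict to a plane on which the polar form is nondegenerate (respectively, on which $f$ is hyperbolic of rank $2$) and complete the square.

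Given forms $f$ and $h$, each point is a zero of exactly one of the $q+1$ combinations $\alpha f+\beta h$ with $[\alpha:\beta]\in\PP^1(k)$, or else of all of them. So for any subset $A$ of $V$ or of $\PP(V)$,
\begin{equation}\label{eq:pencil}
\sum_{[\alpha:\beta]}\#\{x\in A:(\alpha f+\beta h)(x)=0\}=\#A+q\cdot\#\{x\in A:f(x)=h(x)=0\}.
\end{equation}

\subsection{Zeros on an affine hyperplane}

Fix a linear form $\ell\neq0$ and let $A=\{\ell=1\}$. For a form $f\neq 0$, define $b(f)$ so that the proportion of $A$ on which $f$ vanishes is $(1+b(f))/q$. Let $s(f)$ be the proportion of $A$ lying in $\rad f$, and put
\[
c(f):=q^2s(f)-b(f).
\]
By \eqref{eq:pencil}, the proportion of $A$ on which a pencil vanishes is
\begin{equation}\label{eq:bias}
q^{-2}\Bigl(1+\sum_f b(f)\Bigr),
\end{equation}
where $f$ runs over the $q+1$ members up to scaling.

\begin{lemma}\label{lem:bias}
Let $f$ be a nonzero quadratic form.
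\begin{enumerate}[(a)]
\item We have $b(f)\leq 1$. Unless $f$ is hyperbolic of rank $2$, we have $b(f)\leq 1/q$.
\item If $\rk f=4$ then $c(f)\leq 1/q$. If $\rk f\geq5$ then $c(f)\leq 1/q^2$. If $\ell$ is tangent to $f$ then $c(f)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\rho=\rk f$ and $\epsilon=\epsilon(f)$. If $\ell$ is nonzero on $\rad f$, then $A$ maps onto $V/\rad f$ with fibres of equal size. So $s(f)=q^{-\rho}$ and $b(f)=\epsilon(q-1)q^{-\rho/2}$.

Otherwise $s(f)=0$. If $\rho'$ and $\epsilon'$ are the invariants of $f|_{\ker\ell}$, then (F1) gives
\[
b(f)=\epsilon q^{1-\rho/2}-\epsilon'q^{-\rho'/2}.
\]
By (F3), this vanishes when $\ell$ is tangent. When $\ell$ is not tangent, it equals $\epsilon q^{1-\rho/2}$ for even $\rho$, equals $\pm q^{(1-\rho)/2}$ for odd $\rho\geq 3$, and equals $-1$ for $\rho=1$. All the inequalities follow.
\end{proof}

\subsection{The number of zeros of a stable net}

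Suppose three quadratic forms in $m\geq 7$ variables have $N$ common zeros in $k^m$. Warning \cite{War} proved that $N$ is divisible by the characteristic and that $N\geq q^{m-6}$. Heath-Brown \cite[Theorem~2]{HBcw} proved that if the zeros do not form a subspace, then $N>q^{m-6}$, and moreover $N\geq 2q^{m-6}$ when $q\geq4$. Further refinements appear in \cite{LP}; we prove directly what we need for $q=3$. Put $\theta_m:=(q^{m-6}-1)/(q-1)$.

\begin{lemma}\label{lem:lower}
Let $W$ be a stable net on a space of dimension $m$. Then $m\geq 8$ and $\#Z>2\theta_{\min(m,10)}$.
\end{lemma}

\begin{proof}
Stability gives $m\geq 7$. Hence $Z$ is nonempty and $m>w(W)\geq 7$. If $m\geq 11$, then $\#Z\geq\theta_{11}>2\theta_{10}$. The zeros do not form a subspace, since it would have codimension at most $6$. This settles the case $q\geq 4$, and shows that $\#Z>\theta_m$ when $q=3$.

Let $q=3$. Consider any three forms in $m\geq 8$ variables, with $z$ projective zeros. Then $z\equiv1\pmod 3$ and $z\geq\theta_m$. Let $X$ be the number of these points in the kernel of a uniformly random linear form. The expectations of $X$ and $X(X-1)$ are $z/3$ and $z(z-1)/9$. If $\alpha<\beta$ and $X$ only takes values in $\{\alpha\}\cup[\beta,\infty)$, then $(X-\alpha)(X-\beta)\geq0$, and so
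\[
z^2-(3\alpha+3\beta-2)z+9\alpha\beta\geq0.
\]
For $m=8$ we may take $(\alpha,\beta)=(1,4)$, and we find that $z=4$ or $z\geq10$. For $m=9$ we may therefore take $(4,10)$, and we find that $z=13$ or $z\geq 28$. For $m=10$ we take $(13,28)$, and we find that $z=40$ or $z\geq82$. Since $(\theta_8,\theta_9,\theta_{10})=(4,13,40)$, the lemma follows.
\end{proof}

\section{Pencils of quadrics}\label{sec:pencils}

In this section we show that the smooth zeros of a stable pencil do not lie in a hyperplane, and that a quadric with $w\geq 3$ is determined by its smooth zeros.

\begin{lemma}\label{lem:rankfour}
A stable pencil has at most two members of rank $4$, up to scaling.
\end{lemma}

\begin{proof}
Suppose $f_1,f_2,f_3$ are three such members, scaled so that $f_1+f_2+f_3=0$. They are elliptic. We divide by the common radical, so that the spaces $R_i=\rad f_i$ meet pairwise in $0$. They are pairwise orthogonal for every member, because any two of the $f_i$ span the pencil.

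Let $m=\dim V$. The spaces $R_1$ and $R_2$ embed as orthogonal subspaces of $V/R_3$, so $2(m-4)\leq4$. Stability and the Chevalley--Warning theorem give $m\geq6$. Thus $m=6$, and the restriction of the pencil to $R_i$ is spanned by one binary form.

If two of these three binary forms are isotropic, then the pencil vanishes on a subspace of dimension $2$, contrary to stability. Otherwise two are anisotropic, say those on $R_1$ and $R_2$. Then $f_3$ is hyperbolic of rank $4$ on $R_1\oplus R_2$, which is impossible as $f_3$ is elliptic of rank $4$.
\end{proof}

\begin{proposition}\label{prop:pencil}
For any linear form $\ell\neq0$, a stable pencil has a smooth zero with $\ell=1$.
\end{proposition}

\begin{proof}
A zero which is not smooth lies in the radical of some member. By \eqref{eq:bias}, the proportion of smooth zeros in $\{\ell=1\}$ is therefore at least $q^{-2}(1-\sum_f c(f))$. Lemmas~\ref{lem:bias} and~\ref{lem:rankfour} give
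\[
\sum_f c(f)\leq\frac2q+\frac{q-1}{q^2}<1.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:determined}
Let $g$ be a form with $w(g)\geq3$, and let $\ell\neq 0$ be a linear form. Let $d$ be a quadratic form vanishing at all smooth zeros of $g$ with $\ell=1$.
\begin{enumerate}[(a)]
\item If $\rk g\geq5$, or if $\ell$ is tangent to $g$, then $d\in kg$.
\item If $\ell$ is nonzero on $\rad g$, then $d$ agrees with a multiple of $g$ on $\ker\ell$.
\end{enumerate}
In particular, a quadratic form vanishing at all smooth zeros of $g$ lies in $kg$.
\end{lemma}

\begin{proof}
(a) Suppose $d$ and $g$ span a pencil. Comparing \eqref{eq:bias} with the proportion of smooth zeros of $g$, we obtain
\[
\sum_{f\neq g}b(f)\ \geq\ (q-1)(1+b(g))-q^2s(g)\ \geq\ (q-1)(1-c(g))\ \geq\ (q-1)(1-q^{-2}).
\]
At most one member is hyperbolic of rank $2$, since otherwise $w(g)\leq2$. So the left side is at most $2-1/q$ by Lemma~\ref{lem:bias}. This is a contradiction for every $q\geq3$.

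(b) Choose $y\in\rad g$ with $\ell(y)=1$, and let $U=\ker\ell$. Let $u$ be a smooth zero of $g|_U$ and put $t=g(u,\cdot)$. The form $v\mapsto d(v+t(v)y)$ on $U$ vanishes at the smooth zeros of $g|_U$ with $t=1$. By (a) it is a multiple of $g|_U$. Since $t(u)=0$, we get $d(u)=0$. As $u$ was arbitrary, (a) shows that $d|_U$ is a multiple of $g|_U$.
\end{proof}

\section{Singular points of stable nets}\label{sec:sing}

In this section and the next, $W$ satisfies the hypotheses of Theorem~\ref{thm:nets}.

\begin{proof}[Proof of Theorem~\ref{thm:nets}(a)]
Since $x$ is not smooth, it lies in the radical of some nonzero member. Suppose it lies in the radical of every member of a pencil $\Lambda\subset W$, and let $h\in W\setminus\Lambda$. Then $h(x,\cdot)\neq0$. By Proposition~\ref{prop:pencil}, there is a smooth zero $v$ of $\Lambda$ with $h(x,v)=1$. The vector $v-h(v)x$ is a zero of $W$. There the differentials of $\Lambda$ are the same as at $v$ and they vanish on $x$, while that of $h$ does not. So this zero is smooth, a contradiction.
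\end{proof}

For $0\neq g\in W$ put $Z_g:=Z\cap\PP(\rad g)$. Then $Z$ is the disjoint union of the $q^2+q+1$ sets $Z_g$. When $g$ is fixed, a \emph{class} means one of the $q+1$ points of $\PP(W/kg)$, and we represent it by a member $f\notin kg$.

\begin{lemma}\label{lem:noline}
The set $Z_g$ contains no line. Hence it has no three collinear points, and at most $q+2$ points in any plane.
\end{lemma}

\begin{proof}
Suppose $x$ and $x'$ span a line in $Z_g$. Let $g,f,h$ be a basis of $W$, and put
\[
M(v):=\begin{bmatrix}f(x,v)&f(x',v)\\ h(x,v)&h(x',v)\end{bmatrix}.
\]
If $v$ is a zero of $g$, then the conditions for $v+ax+a'x'$ to be a zero of $W$ form a linear system in $(a,a')$ with matrix $M(v)$. If $v$ is a smooth zero of $g$ and $\det M(v)\neq0$, the solution is a smooth zero of $W$. So $\det M$ vanishes at all smooth zeros of $g$, and $\det M\in kg$ by Lemma~\ref{lem:determined}. Since $w(\det M)\leq2$, we get $\det M=0$.

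By unique factorization, either the rows or the columns of $M$ are linearly dependent over $k$. In both cases some point of the line lies in the radicals of two independent members, contrary to part (a).

A line with three points in $Z_g$ is contained in $Z_g$. The bound for a plane follows by considering the $q+1$ lines through one point.
\end{proof}

\subsection{The tangent space}

Projecting from a point of $Z$ lets us dispense with one of the three equations.

\begin{lemma}\label{lem:project}
Let $x\in Z_g$, let $f\in W\setminus kg$, and let $H_f=\ker f(x,\cdot)$. There is no $v\in H_f\setminus T_x$ with $g(v)=f(v)=0$ such that $g(v,\cdot)$ and $f(v,\cdot)$ are linearly independent on $H_f$.
\end{lemma}

\begin{proof}
Suppose $v$ exists, and complete $g,f$ to a basis by $h$. Then $h(x,v)\neq0$, so $v+tx$ is a zero of $W$ for some $t\in k$. On $H_f$, the differentials of $g$ and $f$ at this zero are the same as at $v$. They vanish on $x\in H_f$, while that of $h$ does not. So $v+tx$ is smooth, a contradiction.
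\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nets}(b)]
Write $g=g_x$, $T=T_x$ and $R=\rad g$, and suppose $\rk g|_T\leq1$. As $T$ has codimension $2$, (F3) shows that $\rk g\in\{4,5\}$ and $R\subseteq T$. All members of $W$ descend to $T/kx$. By Lemma~\ref{lem:noline}, they have no nontrivial common zero on $R/kx$. Since $m\geq8$, there are two cases.

\emph{Case 1: $\dim R/kx\geq3$.} Choose a plane in $\PP(R/kx)$. It is partitioned by the zero sets of the $q+1$ classes. No class vanishes on the whole plane, because every ternary form is isotropic, and at most one class vanishes on a line. The zero set of a class with no smooth zero in the plane is a point or a line. If at most one class had a smooth zero there, the plane would have at most $3q+1<q^2+q+1$ points. So $f|_R$ has a smooth zero for at least two classes $f$.

On the other hand, $g|_{H_f}$ has a smooth zero unless $\rk g=4$ and $H_f$ is tangent to $g$. This happens for at most one class. Indeed, the line $\PP(T/R)$ then contains a rational point of the elliptic quadric, and $\PP(H_f/R)$ must be the tangent plane at that point.

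Choose $f$ so that both $f|_R$ and $g|_{H_f}$ have smooth zeros. By (F2), there is a smooth zero $v\notin T$ of $g|_{H_f}$. By (F4), we may move $v$ within $v+R$ so that $f(v)=0$ and $f(v,\cdot)|_R\neq0$. Since $g(v,\cdot)$ vanishes on $R$, this contradicts Lemma~\ref{lem:project}.

\emph{Case 2: $m=8$ and $\rk g=5$.} Here $S=\rad(g|_T)$ has dimension $5$. By stability $Z$ contains no line, so $W$ has no nontrivial zero on the $4$-dimensional space $S/kx$. By \eqref{eq:pencil}, the numbers of zeros of the $q+1$ classes on this space add up to $q^4+q$. For a form of rank at most $3$ the number is divisible by $q^2$. Hence $\rk f|_S=4$ for some class $f$.

By (F3), the form $g|_{H_f}$ has rank $3$ and $T$ is tangent to it. So there are independent linear forms $\ell,u,z$ on $H_f$, and $\gamma\in k^\times$, with
\[
g|_{H_f}=\ell u+\gamma z^2,\qquad T=\{\ell=0\},\qquad S=\{\ell=z=0\}.
\]
Let $S_1=S\cap\ker u$. For $t\in k$, the coset $A_t=\{\ell=1,\ z=t,\ u=-\gamma t^2\}$ of $S_1$ consists of smooth zeros of $g|_{H_f}$, whose differentials vanish on $S_1$. To contradict Lemma~\ref{lem:project}, it suffices to find $v$ in some $A_t$ with $f(v)=0$ and $f(v,\cdot)|_{S_1}\neq0$.

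If $f|_{S_1}$ has a smooth zero, we use (F4). If not, then $u$ is tangent to $f|_S$. That is, $u=f(y,\cdot)$ on $S$ for some $y\in S_1$ with $f(y)=0$. On $H_f$ we then have $f(y,\cdot)=u+\alpha z+\beta\ell$ for some $\alpha,\beta\in k$. This takes the constant value $-\gamma t^2+\alpha t+\beta$ on $A_t$, which is nonzero for some $t$ because $q\geq3$. For this $t$, the function $f$ is affine and nonconstant on every line in $A_t$ with direction $y$. Its zero on such a line is the required $v$.
\end{proof}

\section{Secants and the size of the base locus}\label{sec:secants}

We now bound $\#Z_g$ and compare the result with Lemma~\ref{lem:lower}. Fix $g$ and write $R=\rad g$. For a class $f$, put $C_f:=R\cap\rad f$. By Theorem~\ref{thm:nets}(a), every member outside the pencil $\langle f,g\rangle$ is anisotropic on $C_f$, and so $\dim C_f\leq2$. For distinct classes $f$ and $f'$, the spaces $C_f$ and $C_{f'}$ are orthogonal with respect to every member of $W$.

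By Lemma~\ref{lem:noline}, exactly one class vanishes on the secant line through two given points of $Z_g$. We call it the \emph{class of the secant}.

\begin{lemma}\label{lem:secant}
Assume that $m\geq9$ and $\dim R\geq4$. Then a secant of $Z_g$ of class $f$ meets $\PP(C_f)$.
\end{lemma}

\begin{proof}
Let $x,x'\in Z_g$ span the secant, and put $\mu=f(x,\cdot)$ and $\mu'=f(x',\cdot)$. We must show that $\mu$ and $\mu'$ are linearly dependent. Suppose they are not. Choose $h\in W$ with $h(x,x')=1$, and let $V'$ be the orthogonal complement of $kx+kx'$ with respect to $h$. For $v\in V'$, the values of $g,f,h$ at $v+ax+a'x'$ are
\[
g(v),\qquad f(v)+a\mu(v)+a'\mu'(v),\qquad h(v)+aa'.
\]
We first observe:
\begin{itemize}
\item[$(*)$] If $v\in V'$ is a smooth zero of $g$ at which exactly one of $\mu,\mu'$ vanishes, then $f(v)=0$.
\end{itemize}
Indeed, say $\mu'(v)=0$ and $f(v)\neq0$. Then $a=-f(v)/\mu(v)$ and $a'=-h(v)/a$ give a zero of $W$. The Jacobian of $(f,h)$ with respect to $(a,a')$ is $a\mu(v)\neq0$, so this zero is smooth.

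Let $R'=R\cap V'$, which has dimension $\dim R-2\geq 2$, and let $E=R'\cap\ker\mu\cap\ker\mu'$. The forms $f$ and $h$ have no nontrivial common zero in $E$, since such a zero and $x$ would span a line in $Z_g$. We claim that $\dim E\leq1$.

Suppose $\dim E\geq2$. If $v$ is any vector as in $(*)$, then $f$ vanishes on $v+E$. Hence $f|_E=0$, the form $h|_E$ is anisotropic, and $\dim E=2$.

Assume first that the restrictions of $g$ to $V'\cap\ker\mu$ and $V'\cap\ker\mu'$ both lack smooth zeros. Then $\rk g=4$ and both hyperplanes are tangent. By (F3), either point of tangency is a vector as in $(*)$. But now $E=R'$ has dimension $m-6\geq3$, a contradiction.

So, by symmetry, we may assume that the restriction of $g$ to $H=V'\cap\ker\mu'$ has a smooth zero $v$. By (F2) we may take $\mu(v)\neq0$. By (F4) we may move $v$ within $v+E$ so that $h(v)=0$. Then $v+a'x'$ is a zero of $W$ for every $a'\in k$, with differentials
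\[
g(v,\cdot),\qquad f(v,\cdot)+a'\mu',\qquad h(v,\cdot)+a'h(x',\cdot).
\]
The linear forms $g(v,\cdot)$, $\mu'$ and $h(x',\cdot)$ are independent: the first is nonzero on $H$, and only the last is nonzero on $x$. So some $3\times3$ minor of the Jacobian matrix is a polynomial of degree exactly $2$ in $a'$. Since $q\geq3$, we obtain a smooth zero. This proves the claim.

As $\dim R'\geq2$, we may now assume by symmetry that $\mu'$ is nonzero on $R'$. Then the restriction of $g$ to $H=V'\cap\ker\mu'$ has the same rank and type as $g$. If this rank is $4$, then $\dim R'\geq3$, so the claim shows that $\mu$ is nonzero on $R'\cap H\subseteq\rad(g|_H)$. In either case, $(*)$ and Lemma~\ref{lem:determined} show that some member $f-\lambda g$ vanishes on $H\cap\ker\mu$. It then vanishes on $\ker\mu\cap\ker\mu'$, which has codimension $2$ in $V$. This contradicts stability.
\end{proof}

\begin{proposition}\label{prop:cap}
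If $m\geq9$, then $\#Z_g\leq q+2$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:noline} we may assume that $\dim R\geq4$. Fix $x\in Z_g$. By Lemma~\ref{lem:secant}, every other point of $Z_g$ has the form $x+y$ with $0\neq y\in C_f$, where $f$ is the class of its secant with $x$. If only one class $f$ occurs, then $Z_g\subseteq\PP(kx+C_f)$, and Lemma~\ref{lem:noline} applies. Otherwise, it is enough to show that each class occurs at most once.

Let $x+y_1$ and $x+y_2$ have distinct classes $f_1$ and $f_2$. From $f_1(x+y_2)=0$ we get
\[
f_1(x+y_1,x+y_2)=f_1(x,y_2)=-f_1(y_2)\neq0.
\]
So the secant through these two points has a class $f_3\neq f_1$. It contains a vector $\alpha(x+y_1)+\beta(x+y_2)$ of $C_{f_3}$, with $\alpha\neq0$. This vector is orthogonal to $C_{f_1}$, so
\[
(\alpha+\beta)f_2(x,\cdot)+\alpha f_2(y_1,\cdot)=0\quad\text{on }C_{f_1}.
\]
If $\dim C_{f_1}=2$, then the polar form of $f_2$ is nondegenerate on $C_{f_1}$, so $x$ and $f_2$ determine $y_1\in C_{f_1}$ up to scaling. The same holds trivially if $\dim C_{f_1}=1$. Since $Z_g$ has no three collinear points, the class $f_1$ occurs only once.
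\end{proof}

\begin{lemma}\label{lem:eight}
If $m=8$, then $Z\neq Z_g$.
\end{lemma}

\begin{proof}
Suppose $Z=Z_g$. Then $\#Z_g>2q+2$ by Lemma~\ref{lem:lower}, and so $\dim R=4$.

Assume first that no class vanishes on $R$. If some class is a product of two linear forms on $R$, then $Z_g$ lies in two planes. In each it is the zero set of a ternary form and contains no line, so $\#Z_g\leq2q+2$. Otherwise each class has at most $(q+1)^2$ zeros in $\PP(R)$, and \eqref{eq:pencil} gives
\[
q\cdot\#Z_g\leq(q+1)^3-(q+1)(q^2+1)=q(2q+2).
\]
Both bounds are impossible.

Hence some class $f$ vanishes on $R$. Complete $g,f$ to a basis by $h$. Then $\rk h|_R=4$ by Lemma~\ref{lem:noline}. Let $x\in Z$. Since $f(x,\cdot)\neq0$, there is a smooth zero $v$ of $g$ with $f(x,v)\neq0$. On $v+R$ the form $g$ vanishes, and $f$ cuts out an affine hyperplane. On that hyperplane the quadratic part of $h$ has rank at least $2$. So (F4) gives a point of $Z$ outside $\PP(R)$, a contradiction.
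\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nets}(c)]
If $m\geq10$, then Proposition~\ref{prop:cap} gives
\[
\#Z\leq(q+2)(q^2+q+1)\leq2(q^3+q^2+q+1),
\]
contrary to Lemma~\ref{lem:lower}. If $m=9$ and all the $g_x$ lie in a pencil, then
\[
\#Z\leq(q+2)(q+1)\leq2(q^2+q+1),
\]
again contrary to Lemma~\ref{lem:lower}. The case $m=8$ is Lemma~\ref{lem:eight}.
\end{proof}

\begin{example}\label{ex:two}
Let $q=2$, and let $e(u)=\sum_{i<j}u_iu_j$ on $\F_2^4$. This form is elliptic, and its nontrivial zeros are the four basis vectors and their sum. Consider the net on $\F_2^4\oplus\F_2^4$ spanned by
\[
g=e(u),\qquad f=e(y),\qquad h=y_1(y_2+y_3)+u_1u_2+(u_1+u_2+u_3+u_4)^2.
\]
Then $Z$ consists of the five points with $u=0$ and $e(y)=0$, so it contains no line. The members $g$, $f$ and $g+h$ are elliptic of rank $4$, and the others have rank at least $5$. If a pencil vanished on a $4$-dimensional subspace, then a third member would be elliptic there. That subspace would be $\{u=0\}$, on which only $g$ vanishes. So the net is stable. Nevertheless $Z\subseteq\PP(\rad g)$, and the point with $y=(0,0,0,1)$ also lies in $\rad h$.
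\end{example}

\section{Minimal models and lifting}\label{sec:lift}

It suffices to prove Theorem~\ref{thm:main} for $13$ variables. Throughout this section we suppose that $Q=(Q_1,Q_2,Q_3)$ has no nontrivial zero in $K^{13}$.

\subsection{Minimal models}

Let $M_i$ be the matrix of the polar form of $Q_i$, and let $\Delta(Q)$ be the discriminant of the ternary form $\det(t_1M_1+t_2M_2+t_3M_3)$. It is an integer polynomial in the coefficients of $Q$, homogeneous of some degree $D>0$. It is not the zero polynomial, because every smooth complex plane curve is defined by the determinant of a symmetric matrix of linear forms \cite[Section~4]{Bea}. For $A\in\mathrm{GL}_3(K)$ and $B\in\mathrm{GL}_{13}(K)$ we have
\[
\Delta(A\cdot Q\circ B)=(\det A)^{D/3}(\det B)^{2D/13}\Delta(Q).
\]

Since $\PP^{12}(K)$ is compact, a small perturbation of $Q$ still has no nontrivial zero. So we may assume that $\Delta(Q)\neq0$. We may then assume that $Q$ has coefficients in $\OO$, and that the valuation of $\Delta(Q)$ is least among the integral triples in its orbit. Let $L=\OO^{13}$, and let $\mathcal W$ be the $\OO$-span of the $Q_i$. Suppose $L'\subseteq L$ is a sublattice of index $q^a$, and $G_1,G_2,G_3$ is a basis of $\mathcal W$ with $G_i(L')\subseteq\pi^{b_i}\OO$. Then the forms $\pi^{-b_i}G_i$ are integral on $L'$, so minimality gives
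\begin{equation}\label{eq:minimal}
6a\geq13(b_1+b_2+b_3).
\end{equation}

In particular, if a $j$-dimensional subspace of $\mathcal W/\pi\mathcal W$ vanishes on a subspace of $L/\pi L$ of codimension $a$, then $a\geq13j/6$. So the reduction $W$ of $\mathcal W$ is a stable net. Let $R_0\subseteq L/\pi L$ be the intersection of the radicals of its members, let $V=(L/\pi L)/R_0$, and let $m=\dim V$. By Hensel's lemma, $W$ has no smooth zero. Thus Theorem~\ref{thm:nets} applies to $W$ as a net on $V$.

If $G\in\mathcal W$ and $y\in L$ reduces into $R_0$, then $G(y)$ and $G(y,L)$ lie in $\pi\OO$. Hence
\[
g^\sharp(\bar y):=\pi^{-1}G(y)\bmod\pi
\]
is a well-defined quadratic form on $R_0$, which depends only on the reduction $g\in W$ of $G$.

\begin{lemma}\label{lem:level}
If $g_1,\dots,g_j\in W$ are linearly independent and each $g_i^\sharp$ has rank at most $1$, then $6m\geq39+7j$.
\end{lemma}

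\begin{proof}
The forms $g_i^\sharp$ all vanish on a subspace of $R_0$ of codimension at most $j$. Its preimage $L'\subseteq L$ has index at most $q^{m+j}$. On $L'$ every element of $\mathcal W$ is divisible by $\pi$, and lifts of the $g_i$ are divisible by $\pi^2$. So \eqref{eq:minimal} gives $6(m+j)\geq13(3+j)$.
\end{proof}

\subsection{Lifting a singular point}

Near a point $x\in Z$, two of the equations are solved by Hensel's lemma. For the third, the form $g_x|_{T_x}$ corrects errors of even valuation, and $g_x^\sharp$ corrects errors of odd valuation if its rank is large enough.

\begin{proposition}\label{prop:lift}
For every $x\in Z$, the form $g_x^\sharp$ has rank at most $1$.
\end{proposition}

\begin{proof}
Write $g=g_x$ and suppose $\rk g^\sharp\geq2$. Choose a basis $G,F,H$ of $\mathcal W$ such that $G$ reduces to $g$. Let $Y$ be the set of $z\in L$ which map to the vector $x\in V$ and satisfy $F(z)=H(z)=0$. It is compact. It is nonempty by Hensel's lemma, because the reductions of $F$ and $H$ have independent differentials at $x$. Since $G$ has no zero on $Y$, we may choose $z\in Y$ for which the valuation $d\geq1$ of $G(z)$ is greatest. Write $d=2e+\delta$ with $\delta\in\{0,1\}$.

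The module $\{y\in L:F(z,y)=H(z,y)=0\}$ is a direct summand of $L$. Its reduction is the preimage of $T_x$ in $L/\pi L$, which contains $R_0$. We choose a rank $2$ submodule $P$ of it as follows. If $\delta=0$, it lifts a plane in $T_x$ on which $g$ has nondegenerate polar form; this exists by Theorem~\ref{thm:nets}(b). If $\delta=1$, it lifts a plane in $R_0$ on which $g^\sharp$ has nondegenerate polar form. In both cases $G$, $F$ and $H$ are divisible by $\pi^\delta$ on $P$, and the reduction of $\pi^{-\delta}G|_P$ has rank $2$.

Let $i\geq e$ be least such that $\pi^iG(z,P)\subseteq\pi^d\OO$. The polynomial
\[
\pi^{-d}G(z+\pi^iy)=\pi^{-d}G(z)+\pi^{i-d}G(z,y)+\pi^{2i-d}G(y),\qquad y\in P,
\]
has integral coefficients. If $i=e$, its reduction has quadratic part of rank $2$. If $i>e$, its reduction is affine and nonconstant. In either case the reduction has a zero, which we lift to $y\in P$. The vector $z'=z+\pi^iy$ satisfies
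\[
G(z')\equiv0\pmod{\pi^{d+1}},\qquad F(z')\equiv H(z')\equiv0\pmod{\pi^d}.
\]
It maps to $x\in V$, because $i\geq1$ when $\delta=0$, and $y$ reduces into $R_0$ when $\delta=1$.

Hensel's lemma now gives $z''\in Y$ with $z''\equiv z'\pmod{\pi^d}$. As $x\in\rad g$, we have $G(z',L)\subseteq\pi\OO$. Therefore $G(z'')\equiv G(z')\equiv0\pmod{\pi^{d+1}}$, contrary to the choice of $z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:nets}(c), we have $m\in\{8,9\}$, and there are $m-6$ linearly independent forms among the $g_x$. By Proposition~\ref{prop:lift}, they satisfy the hypothesis of Lemma~\ref{lem:level}. Hence $6m\geq39+7(m-6)$, that is, $m\leq3$. This contradiction shows that $Q$ has a nontrivial zero.
\end{proof}

\end{document}
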